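\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,dsfont}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\step}[1]{\smallskip\noindent\textit{#1.}}
\newcommand{\R}{\mathbb R}
\newcommand{\indic}{\mathds 1}
\newcommand{\opp}{\boldsymbol p}
\newcommand{\bL}{\mathbf L}
\newcommand{\KK}{\mathbb K}
\newcommand{\WW}{\mathbb W}
\newcommand{\HH}{\mathbb H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sW}{\mathsf W}
\newcommand{\sA}{\mathsf A}
\newcommand{\sD}{\mathsf D}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\no}[1]{{:}\,#1\,{:}}
\DeclareMathOperator{\Tr}{Tr}
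\DeclareMathOperator{\re}{Re}

\title[Correlations in trapped Fermi gases]{Correlation Energy and Gaussian Fluctuations\\ of Trapped Fermi Gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Projection operators describe the ground state of a Fermi gas to leading order. The random phase approximation predicts the first correction, and its known proofs rely on translation invariance. We prove it for $N$ fermions in a confining potential, in the mean-field regime $h=N^{-1/d}$ and in every dimension $d\geq2$, when the Fermi surface is regular and its periodic orbits have measure zero. The interaction is of positive type and of arbitrary strength. In dimension three it can be any power $|x|^{-a}$ with $0<a<1$. The correlation energy is asymptotic to $\hbar$ times an explicit functional of the classical flow on the Fermi surface. The linear statistics of the interacting ground state satisfy a central limit theorem, with a variance given by the linearized Vlasov equation. The starting point is an exact asymptotic formula for the commutators of Hartree--Fock projections.
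\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Slater determinant of $N$ fermions is determined by an orthogonal projection of rank $N$ on $L^2(\R^d)$. The Hartree--Fock approximation replaces the ground state of an interacting system by the best such projection, and this paper computes the error. We consider, on $\bigwedge^NL^2(\R^d)$ with $d\geq2$,
\begin{equation*}
\mathsf H_N=\sum_{j=1}^N\Big(\frac{|\opp_j|^2}{2}+V(x_j)\Big)+\frac1N\sum_{j<k}w(x_j-x_k),\qquad h=2\pi\hbar=N^{-1/d},
\end{equation*}
where $\opp=-i\hbar\nabla$ and $V$ is confining. Let $E_N$ be the ground state energy, $E_N^{\rm HF}$ the minimal energy of a Slater determinant, and $P$ the projection associated with any minimizing determinant. Both energies are of order $N$. The difference $E_N-E_N^{\rm HF}$ is the \emph{correlation energy}.

\subsection{The Fermi surface in phase space}
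When $w$ is of positive type, the Wigner transform of $P$ converges to the characteristic function of $\{H\leq\mu\}$, where
\begin{equation}\label{eq:TF}
H(x,\xi)=\frac{|\xi|^2}2+U(x),\quad U=V+w*\varrho,\quad \varrho=\int\indic_{H\leq\mu}\dd\xi,\quad \int\varrho=1.
\end{equation}
These are the Thomas--Fermi equations. Their solution is unique, by strict convexity of the Thomas--Fermi functional. The \emph{Fermi surface} is $\Sigma=\{H=\mu\}\subset\R^{2d}$. It carries the Liouville measure $\mathrm d\sigma=\mathrm dS/|\nabla H|$, which is invariant under the Hamiltonian flow of $H$. The number of one-particle levels within $\hbar$ of $\mu$ is at most of the order of
\begin{equation*}
n:=N\hbar,
\end{equation*}
which tends to infinity because $d\geq2$.

\subsection{Motivation: commutators and the random phase approximation}
Using a bound of Fournais and Mikkelsen~\cite{FM}, Lafleche~\cite{Laf} showed that spectral projections of Schr\"odinger operators have the Besov regularity of characteristic functions. He also showed that projections cannot be more regular. In the scaled norm $\|A\|_{\mathcal L^2}^2=h^d\Tr|A|^2$, his result gives $\|[f,P]\|_{\mathcal L^2}^2\leq C\hbar$ for smooth $f$. Hence the variance of $\sum_jf(x_j)$ in the Slater determinant is $O(n)$. Such bounds were extended to Hartree minimizers in~\cite{CL}. For free fermions, Deleporte and Lambert proved a central limit theorem and conjectured that $n$ is the true order of the variance~\cite{DL1}. They obtained further commutator estimates in~\cite{DL3} and the limiting variance for $d=1$ in~\cite{DL2}. On compact manifolds, related limits appear in Szeg\H o-type theorems~\cite{GO,LRS}.

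Density fluctuations of variance $n$ have an interaction energy of order $n/N=\hbar$. At this order the true ground state gains energy by screening them, and a projection no longer describes it. Bohm and Pines~\cite{BP}, Gell-Mann and Brueckner~\cite{GB} and Sawada~\cite{Saw} predicted the gain by what is called the random phase approximation. On the three-dimensional torus with $V=0$, their formula was proved by Benedikter, Nam, Porta, Schlein and Seiringer~\cite{BNPSS1,BNPSS2} for weak interactions, following the second order bounds of~\cite{HPR}. Large interactions were treated in~\cite{BPSS,CHN1}, the Coulomb interaction by Christiansen, Hainzl and Nam~\cite{CHN2,CHN3}, and the two-dimensional torus in~\cite{CaL}. An upper bound in the thermodynamic limit is proved in~\cite{BLPS}.

All these proofs use plane waves and conservation of momentum. For inhomogeneous systems there are bounds on the correlation energy~\cite{Bach,GS} and formal computations~\cite{KR}. We know of no derivation of the random phase approximation for them. One difficulty is that the eigenfunctions are unknown. Another is that there is no control of the gap at the Fermi level, so a diverging number of particles may be excited at almost no cost.

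\section{Main results}

Theorem~\ref{thm:energy} gives the correlation energy, and Theorem~\ref{thm:fluct} the fluctuations of the ground state. Both are built on Theorem~\ref{thm:com}, which turns the commutator bound above into an asymptotic formula.

\subsection{Operators on the Fermi surface}
We write $w(x)=\int e^{ik\cdot x}\widehat w(k)\dd k$. Throughout the paper, $V\in C^2(\R^d)$ tends to $+\infty$ at infinity and one of the following holds.
\begin{itemize}
\item[(R)] $d\geq2$, $w$ is even, $\widehat w\geq0$ and $(1+|k|^2)\,\widehat w\in L^1(\R^d)$.
\item[(S)] $d=3$ and $w(x)=c\,|x|^{-a}$, with $c>0$ and $0<a<1$.
\end{itemize}
In both cases $U\in C^2$. We also make the assumption that is usual for two-term Weyl laws~\cite{DG}.
\begin{itemize}
\item[(P)] $\nabla U\neq0$ on $\{U=\mu\}$, and the periodic points of the flow on $\Sigma$ form a set of $\sigma$-measure zero.
\end{itemize}
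On $L^2(\Sigma,\sigma)$, let $L$ be the self-adjoint generator of the flow, and for $\omega>0$ set
\begin{equation*}
L=-i\,(\xi\cdot\nabla_x-\nabla U\cdot\nabla_\xi),\qquad \Lambda=|L|,\qquad S_\omega=\Lambda\,(\Lambda^2+\omega^2)^{-1/2}.
\end{equation*}
Functions of $x$ are regarded as functions on $\Sigma$. Let $\sW_w$ be the integral operator on $L^2(\Sigma,\sigma)$ with kernel $w(x-x')$. It is nonnegative. It is also compact, since the $x$-marginal of $\sigma$ has a bounded density with compact support.

\subsection{The correlation energy}
With $G(t)=\ln(1+t)-t$, define
\begin{equation*}
\cE(w)=\frac1{2\pi}\int_0^\infty\Tr G(S_\omega\sW_wS_\omega)\dd\omega\leq0 .
\end{equation*}

\begin{thm}\label{thm:energy}
The number $\cE(w)$ is finite and, as $N\to\infty$,
\begin{equation*}
E_N=E_N^{\rm HF}+\hbar\,\cE(w)+o(\hbar).
\end{equation*}
\end{thm}

\begin{remark}
There is no smallness assumption on $w$ and no closed shell condition on $N$. On a torus with constant $U$, the operator $L$ acts on the Fourier mode $k$ as multiplication by $\xi\cdot k$, and $\cE(w)$ becomes the formula of~\cite{BNPSS2,BPSS,CHN1}. The Coulomb case $a=1$ is not covered. There the correlation energy on the torus is of order $\hbar\ln\hbar$~\cite{CHN2,CHN3}, so $a<1$ is the natural range for a correction of order $\hbar$.
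\end{remark}

\subsection{Fluctuations of the ground state}
For a real function $f$ on $\R^d$, let
\begin{gather*}
X_f=\frac1{\sqrt n}\Big(\sum_{j=1}^Nf(x_j)-\Tr(fP)\Big),\\
\cV_w(f)=\frac1\pi\int_0^\infty\ip{S_\omega f,(1+S_\omega\sW_wS_\omega)^{-1}S_\omega f}\dd\omega .
\end{gather*}
Define $\Omega\geq0$ by $\Omega^2=\Lambda(1+\sW_w)\Lambda$ in the sense of forms. The integrand equals $\ip{\Lambda f,(\Omega^2+\omega^2)^{-1}\Lambda f}$, so that $\cV_w(f)=\frac12\|\Omega^{-1/2}\Lambda f\|^2$.

\begin{thm}\label{thm:fluct}
Let $\Psi_N$ be normalized with $\ip{\Psi_N,\mathsf H_N\Psi_N}\leq E_N+o(\hbar)$. Let $f$ be a real Schwartz function with $\int|\widehat f|^2/\widehat w<\infty$, a condition which always holds in case {\rm(S)}. Then the law of $X_f$ under $|\Psi_N|^2$ converges to the centered Gaussian law of variance $\cV_w(f)$, and $\|X_f\Psi_N\|^2\to\cV_w(f)$.

If moreover {\rm(R)} holds and $\Psi_N$ is a ground state, then for all $t\in\R$
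\begin{equation}\label{eq:dyn}
\ip{X_f\Psi_N,e^{-it(\mathsf H_N-E_N)/\hbar}X_f\Psi_N}\to\tfrac12\ip{\Omega^{-1/2}\Lambda f,e^{-it\Omega}\,\Omega^{-1/2}\Lambda f}.
\end{equation}
\end{thm}

\begin{remark}
A perturbation $u\dd\sigma$ of $\indic_{H\leq\mu}$ evolves under the linearized Vlasov equation by $i\partial_tu=L(1+\sW_w)u$. If the part of $u$ that is even in $\xi$ is written $\Lambda u'$, this formally gives $\partial_t^2u'=-\Omega^2u'$. So~\eqref{eq:dyn} says that the excitation energies seen by the density are $\hbar$ times the frequencies of the linearized Vlasov equation.
\end{remark}

\subsection{Asymptotics of commutators}

\begin{thm}\label{thm:com}
Let $f\in C_b^\infty(\R^d)$ be real. Let $\gamma_N$ be the one-particle density operator, of trace $N$, of a state $\Psi_N$ as in Theorem~\ref{thm:fluct}. Then $\|\gamma_N-P\|_{\mathcal L^2}^2=o(\hbar)$ and
\begin{equation*}
\lim\frac1\hbar\|[f,P]\|_{\mathcal L^2}^2=\lim\frac1\hbar\|[f,\gamma_N]\|_{\mathcal L^2}^2=\ip{f,|L|f}_{L^2(\Sigma,\sigma)} .
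\end{equation*}
\end{thm}

\begin{remark}
The limit is positive unless $\nabla f=0$ on $\{U<\mu\}$. The proof for $P$ applies equally to $\indic(|\opp|^2/2+U\leq\mu)$. Without the assumption on periodic orbits, it still bounds the lower limit by $\ip{f,|L|f}$ from below. This gives a lower bound of the order discussed in~\cite[Remark~2.2]{Laf}.
\end{remark}

We treat particle--hole pairs as approximate bosons, following~\cite{Saw,BNPSS1,CHN1}. The completion of squares in Sections~\ref{sec:bosons} and~\ref{sec:singular} is inspired by~\cite{CHN3}. Three observations replace translation invariance.
\begin{itemize}
\item Commutators with $P$ determine the distribution of the pair energies, without any information on eigenfunctions.
\item Bosonization only requires $o(n)$ excitations, and this follows from (P).
\item The rest of the density almost commutes with the bosons. It acts as a static charge, whose screened energy is positive.
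\end{itemize}

\section{The explicit example of harmonic potentials}

Assumption (P) concerns $U$ rather than $V$, but $U$ can be prescribed. Given $U$, define $\mu$ and $\varrho$ as in~\eqref{eq:TF} and take $V=U-w*\varrho$. For instance, if $U=\frac12\sum_j\nu_j^2x_j^2$ with $\nu_1/\nu_2$ irrational, every periodic orbit lies in $\{x_1=\xi_1=0\}$ or in $\{x_2=\xi_2=0\}$, so (P) holds. This gives examples for every $w$.

Suppose instead that $V=\frac12\sum_j\nu_j^2x_j^2$. Then the center of mass is an oscillator which decouples from the other variables, as in Kohn's theorem~\cite{Kohn}. For every $w$, the ground state variance of $X_{x_1}$ is therefore exactly $1/(2\nu_1)$, and this mode has frequency $\nu_1$. This provides a check of our formulas. We have $L^2x_1=\partial_1U$, and the divergence theorem gives
\begin{equation*}
\sW_w\,\partial_1U=-\partial_1w*\varrho,\qquad \|\Lambda x_1\|^2=\int_\Sigma\xi_1^2\dd\sigma=|\{H\leq\mu\}|=1 .
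\end{equation*}
Hence $(1+\sW_w)\Lambda^2x_1=\nu_1^2x_1$. It follows that $\Omega\Lambda x_1=\nu_1\Lambda x_1$ and $\cV_w(x_1)=1/(2\nu_1)$, as expected.

\section{Commutators converge to functions on the Fermi surface}\label{sec:onebody}

We denote by $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ the operator, trace and Hilbert--Schmidt norms, without scaling, and we write $P^\perp=1-P$. Limits are taken as $\hbar\to0$ with all other parameters fixed, and estimates are for small $\hbar$. Adding constants to $V$ and $w$ does not affect the theorems, so we assume $V\geq0$ and $w\geq0$.

We call a function $v$ \emph{regular} if $v(x)=\int\cos(k\cdot x)\,m(\mathrm dk)$ for a nonnegative measure $m$ with $\int(1+|k|^2)\dd m<\infty$. Then
\begin{equation}\label{eq:bochner}
v(x-y)=\int f_\alpha(x)f_\alpha(y)\dd\alpha ,
\end{equation}
where $f_\alpha$ runs over the functions $\cos(k\cdot x)$ and $\sin(k\cdot x)$, each family carrying the measure $m$. In case (R), $w$ is regular. In case (S) we decompose $w$ in the spirit of~\cite{FdL}. With $v_\ell(x)=e^{-|x|^2/\ell^2}$ and $0<r\leq1$, write
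\begin{equation}\label{eq:wr}
w=c_a\int_0^\infty v_\ell\,\frac{\mathrm d\ell}{\ell^{1+a}},\qquad w_r:=c_a\int_0^\infty\min\Big(1,\frac{\ell^3}{r^3}\Big)v_\ell\,\frac{\mathrm d\ell}{\ell^{1+a}} .
\end{equation}
The function $w_r$ is regular, $w_r(0)=Cr^{-a}$, and $\|\nabla^j(w-w_r)\|_{L^1}\leq Cr^{3-a-j}$ for $j\leq2$. Moreover $\widehat w_r\geq\widehat w_1\geq c\,(1+|k|)^{a-6}$, and $\sW_{w_r}$ increases to $\sW_w$ in norm as $r\to0$.

\subsection{The Fock operator}
Let $\rho(x)=P(x,x)$, and let $v\odot Q$ be the operator with kernel $v(x-y)Q(x,y)$. Since $w\geq0$, the minimizer $P$ projects on $N$ lowest eigenfunctions (see~\cite{LS}) of
\begin{equation*}
F=F_0-N^{-1}w\odot P,\qquad F_0=\tfrac12|\opp|^2+U_\hbar,\qquad U_\hbar=V+N^{-1}w*\rho .
\end{equation*}
Let $\mu_\hbar$ be the $N$-th eigenvalue of $F$, and put $e=|F-\mu_\hbar|/\hbar$. Fix an orthonormal basis $(\psi_p)$ diagonalizing $F$ and $P$, with $e\psi_p=e_p\psi_p$. We will use that the density of a projection at $x$ is the supremum of $|u(x)|^2$ over the unit vectors of its range.

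\begin{lem}\label{lem:fock}
We have $\|F-F_0\|=o(\hbar)$, $U_\hbar-U\to0$ in $C_b^2$ and $\mu_\hbar\to\mu$. The Wigner transform of $P$ converges weakly to $\indic_{H\leq\mu}$. In case {\rm(S)},
\begin{equation}\label{eq:sup}
\|u\|_{L^\infty}\leq C\hbar^{-3/2}\|(F_0+1)u\|_{L^2},
\end{equation}
and the density of $\indic(F\leq\mu_\hbar+2)$ is bounded by $CN$.
\end{lem}

\begin{proof}
A trial state gives $E_N^{\rm HF}\leq CN$, so $\Tr((|\opp|^2+V)P)\leq CN$. For regular $v$, Formula~\eqref{eq:bochner} gives $0\leq v\odot P\leq v(0)$. This proves the first claim in case (R).

In case (S), Hardy's inequality gives $\|w\odot P\|_2^2\leq CN\hbar^{-2}$, and the Lieb--Thirring inequality gives $w*\rho\leq CN$. Thus $\|F-F_0\|$ and $\mu_\hbar$ are bounded. Since $U_\hbar\geq0$, the kernel of $(F_0+1)^{-1}$ is dominated by that of $(|\opp|^2/2+1)^{-1}$. This gives~\eqref{eq:sup} and then the density bound. In particular $|P(x,y)|\leq CN$. With $r=\hbar$ we obtain
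\[
\|w\odot P\|\leq w_r(0)+CN\|w-w_r\|_{L^1}\leq C\hbar^{-a},
\]
which proves the first claim.

The measures $\rho/N$ are tight. If $\varrho'$ is the limit of a subsequence, then $w*\rho/N\to w*\varrho'$ in $C_b^2$. For regular $w$ this follows by dominated convergence in Fourier variables. In case (S) one also uses the bounds on $w-w_r$ and on $\rho$. So $F$ differs from $|\opp|^2/2+V+w*\varrho'$ by $o(1)$ in norm, and $P$ minimizes the trace of the latter operator up to $o(N)$. By the Weyl law in phase space~\cite{FLS}, $\mu_\hbar$ and the Wigner transform of $P$ converge to the Fermi level and the Fermi sea of its symbol. Hence $\varrho'$ solves~\eqref{eq:TF}, and $\varrho'=\varrho$.
\end{proof}

In particular,
\begin{equation}\label{eq:tight}
\ip{u,(|\opp|^2+V)u}\leq C\|u\|^2\quad\text{on the range of }\indic(F\leq\mu_\hbar+2).
\end{equation}

\subsection{Levels near the Fermi energy}
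The next lemma is classical for a fixed smooth potential. Ours is only $C^2$ and depends on $\hbar$, so we give a proof. It uses wave packets, as in~\cite{CRR}.

\begin{lem}\label{lem:count}
There are $c,C>0$ such that $\Tr\indic(e\leq E)\leq CnE$ for $1\leq E\leq c/\hbar$, and
$\limsup n^{-1}\Tr\indic(e\leq\eps)\leq C\eps$ for $0<\eps\leq1$.
\end{lem}

\begin{proof}
For $z=(x,\xi)$, let $[g]_z(y)=\hbar^{-d/4}g(\frac{y-x}{\sqrt\hbar})e^{i\xi\cdot(y-x)/\hbar}$. Set $\|g\|_*=\|(1+|y|^2)g\|_{L^2}+\|\Delta g\|_{L^2}$. Separating two packets in position and in momentum gives
\begin{equation}\label{eq:overlap}
|\ip{[g]_z,[g']_{z'}}|\leq C\|g\|_*\|g'\|_*\,(1+|z-z'|^2/\hbar)^{-1}.
\end{equation}
Fix a normalized $g\in C_c^\infty$, and $c_0\in(0,1)$ such that $\nabla H\neq0$ on $\Sigma'=\{|H-\mu|\leq c_0\}$. There is $T_0\in(0,1]$ such that all orbits in $\Sigma'$ are injective on $[0,T_0]$. Put $H_\hbar=|\xi|^2/2+U_\hbar$ and $Q=\indic(|F-\mu'|\leq\hbar/T)$, where $T\geq T_0$ and $|\mu'-\mu|\leq c_0/2$. The number $\mu'$ may depend on $\hbar$.

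\step{Step 1: one packet} Let $z_\hbar\to z\in\Sigma'$, and suppose that the orbit of $z$ is injective on $[0,T]$. We claim that, with $C$ independent of $T$ and $z$,
\begin{equation}\label{eq:packet}
\limsup\hbar^{-1/2}\|Q[g]_{z_\hbar}\|^2\leq C/T .
\end{equation}
Let $z_t=(x_t,\xi_t)$ be the orbit of $z_\hbar$ under $H_\hbar$. It converges in $C^1$ to the orbit of $z$, so $|z_t-z_s|\geq c_T|t-s|$ on $[0,T]$. Let $g_t$ solve
\[
i\partial_tg_t=\tfrac12\big(-\Delta+y\cdot\nabla^2U(x_t)y\big)g_t,\qquad g_0=g.
\]
It is bounded in the Schwartz class for $t\leq T$. Cut it off smoothly to $|y|\leq\hbar^{-1/4}$, and set $\varphi_t=e^{i\vartheta_t/\hbar}[g_t]_{z_t}$ with $\vartheta_t=\int_0^t(|\xi_s|^2/2-U_\hbar(x_s)+\mu')\dd s$. Taylor expansion of $U_\hbar$ at $x_t$ gives
\begin{equation*}
i\partial_t\varphi_t=\hbar^{-1}(F_0-\mu')\varphi_t+[r_t]_{z_t},\qquad \sup_{t\leq T}\|r_t\|_*\to0,
\end{equation*}
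because $\nabla^2U_\hbar(x_t+\sqrt\hbar y)-\nabla^2U(x_t)\to0$ uniformly for $|y|\leq\hbar^{-1/4}$.

By~\eqref{eq:overlap}, $|\ip{\varphi_t,\varphi_{t+\sqrt\hbar\tau}}|\leq C_T/(1+\tau^2)$. By Duhamel's formula and unitarity, this scalar product equals $\ip{\varphi_0,\varphi_{\sqrt\hbar\tau}}+o(1)$. So the upper limit of its modulus is at most $C/(1+\tau^2)$, with $C$ independent of $T$. Fatou's lemma and~\eqref{eq:overlap} then give, for $|\theta|\leq1$,
\begin{equation*}
\Big\|\int_0^T\theta(t)\varphi_t\dd t\Big\|^2\leq(CT+o(1))\sqrt\hbar,\qquad \Big\|\int_0^T\theta(t)[r_t]_{z_t}\dd t\Big\|^2=o(\sqrt\hbar).
\end{equation*}
Now apply $Q$ to the identity $\varphi_0=\frac1T\int_0^T\varphi_t\dd t-\int_0^T(1-\frac tT)\partial_t\varphi_t\dd t$. Since $\|Q(F_0-\mu')\|\leq\hbar/T+o(\hbar)$, we obtain~\eqref{eq:packet}.

\step{Step 2: counting} Let $u$ be a unit vector in the range of $Q$. By~\eqref{eq:tight}, the probability measure $h^{-d}|\ip{[g]_z,u}|^2\dd z$ gives mass at least $3/4$ to a fixed ball $\mathcal B$. For $z\in\mathcal B$ we have
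\[
(F_0-H_\hbar(z))[g]_z=\sqrt\hbar\,[-i\xi\cdot\nabla g+g^x]_z,
\]
where $g^x$ does not depend on $\xi$, is uniformly bounded and is supported in the support of $g$. Plancherel's formula in $\xi$ and the bound $\|(F_0-\mu')u\|\leq C\hbar$ give
\begin{equation*}
h^{-d}\int_{\mathcal B}(H_\hbar(z)-\mu')^2|\ip{[g]_z,u}|^2\dd z\leq C\hbar .
\end{equation*}
So half of the mass lies in a layer $Y=\{|H_\hbar-\mu'|\leq C_1\sqrt\hbar\}$, with $C_1$ independent of $T$. Summing over a basis of the range of $Q$,
\begin{equation*}
\Tr Q\leq2h^{-d}\int_Y\|Q[g]_z\|^2\dd z .
\end{equation*}
For $T=T_0$, compactness and~\eqref{eq:packet} bound the integrand by $C\sqrt\hbar$. Since $|Y|\leq C\sqrt\hbar$, we get $\Tr Q\leq Cn$. The first claim follows by adding such windows.

Now let $T=1/\eps$ and $\mu'=\mu_\hbar$. The points of $\Sigma$ with period at most $T$ form a compact null set. It has an open neighborhood $O$ in $\R^{2d}$ with $\sigma(\overline O)\leq\eps$. The integrand is at most $C\sqrt\hbar$ on $Y$, and at most $(C\eps+o(1))\sqrt\hbar$ on $Y\setminus O$. By the coarea formula, $(2C_1\sqrt\hbar)^{-1}\indic_Y\dd z$ converges weakly to $\sigma$. This proves the second claim.
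\end{proof}

\subsection{The distribution of pair energies}
The map $\bL A=[F,A]/\hbar$ is self-adjoint on Hilbert--Schmidt operators. If $B=P^\perp BP$, it multiplies the matrix element $B_{pq}$ by the \emph{pair energy} $e_p+e_q$. For real $f$, define
\begin{equation*}
B_f=n^{-1/2}P^\perp fP,\qquad \beta_f=(\Lambda/2)^{1/2}f\in L^2(\Sigma;\R).
\end{equation*}
When $f=f_\alpha$ we write $B_\alpha$, $\beta_\alpha$ and $X_\alpha$.

\begin{prop}\label{prop:pairs}
We have $\|B_\alpha\|_2^2\leq C(1+|k|)$. For real $f,g\in C_b^\infty$ and for $\phi$ bounded and continuous on $[0,\infty)$,
\begin{equation}\label{eq:pairs}
\Tr(B_g^*\,\phi(\bL)B_f)\to\ip{\beta_g,\phi(\Lambda)\beta_f}.
\end{equation}
\end{prop}

\begin{proof}
\step{Step 1: bounds} Lemma~\ref{lem:count} and $\Tr P=n/\hbar$ give $\|P(E+e)^{-1}\|_2^2\leq Cn/E$ for $E\geq1$. Hence, for any operator $R$,
\begin{equation}\label{eq:res}
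\|(E+\bL)^{-1}(P^\perp RP)\|_2^2\leq CnE^{-1}\|RP\|^2 .
\end{equation}
By~\eqref{eq:tight}, $\|(\bL f)P\|\leq C(\|f\|_\infty+\|\nabla f\|_\infty+\hbar\|\Delta f\|_\infty)$. The choice $R=(E+\bL)f$ shows that $\|B_f\|_2$ is bounded. With $E=1+|k|$ it gives the first claim for $|k|\leq1/\hbar$. For larger $k$, use $\|B_\alpha\|_2^2\leq1/\hbar$. The choice $R=\bL f$ and Lemma~\ref{lem:count} give respectively
\begin{equation}\label{eq:tails}
\|\indic(\bL\geq E)B_f\|_2^2\leq C_f/E,\qquad \limsup\|\indic(\bL\leq\eps)B_f\|_2^2\leq C_f\,\eps .
\end{equation}

\step{Step 2: resolvents} Fix $\zeta\notin\R$ and $\delta>0$. Let $\theta(x,\xi)$ be a product of smooth cutoffs in $x$ and in $\xi$, equal to $1$ on a large ball containing $\Sigma$. There is $s\in C_c^\infty(\R^{2d})$ with $|(L-\zeta)s-\theta f|\leq\delta$. To construct it, write $(L-\zeta)^{-1}(\theta f)$ as an integral along the flow, truncate the integral at a large time, and mollify the resulting $C_c^1$ function.

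Let $A=s(x,\opp)\chi(x)$, where $\chi\in C_c^\infty$ equals $1$ on a larger ball. A first order Taylor expansion and Lemma~\ref{lem:fock} give $\bL A=(Ls)(x,\opp)\chi+o(1)$ in norm. The symbol $(L-\zeta)s-\theta f$ is a finite sum of $C_c^\infty$ symbols multiplied by continuous functions of $x$. So its quantization has norm at most $\delta+o(1)$. If the first ball is large enough, \eqref{eq:tight} then shows that $R=(\bL-\zeta)A-f$ satisfies $\|RP\|+\|R^*P\|\leq C\delta+o(1)$. By~\eqref{eq:res},
\begin{equation*}
\|[A,P]-(\bL-\zeta)^{-1}[f,P]\|_2=\|(\bL-\zeta)^{-1}[R,P]\|_2\leq(C_\zeta\delta+o(1))\sqrt n .
\end{equation*}
This operator is off-diagonal with respect to $P$. Its trace against $g$ is therefore bounded by its norm times $\|[g,P]\|_2\leq C\sqrt n$. On the other hand, Lemma~\ref{lem:fock} and the divergence theorem give
\begin{equation*}
\frac1n\Tr(g[A,P])=\frac{h^d}{\hbar}\Tr(P[g,A])\to i\int_{H\leq\mu}\nabla g\cdot\nabla_\xi s=i\int_\Sigma s\,\xi\cdot\nabla g\dd\sigma=\ip{Lg,s}.
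\end{equation*}
Letting $\delta\to0$, we find for $\phi(\lambda)=(\lambda-\zeta)^{-1}$ that
\begin{equation}\label{eq:signed}
n^{-1}\Tr\big(g\,\phi(\bL)[f,P]\big)\to\ip{Lg,\phi(L)f}.
\end{equation}

\step{Step 3: conclusion} Both sides of~\eqref{eq:signed} are bounded by $C\|\phi\|_\infty$, so it extends to all $\phi\in C_0(\R)$. Suppose that $\phi$ is supported in $(0,\infty)$. The left side is then that of~\eqref{eq:pairs}. The right side is $\frac12\ip{g,\Lambda\phi(\Lambda)f}$, because the reflection $\xi\mapsto-\xi$ fixes $f$ and $g$ and changes $L$ into $-L$. The general case follows from~\eqref{eq:tails}.
\end{proof}

\section{Particle--hole pairs converge to bosons}\label{sec:bosons}

\subsection{Second quantization}
We embed the $N$-particle space in the fermionic Fock space, with annihilation operators $a(\cdot)$, and write $\ip A_\Psi=\ip{\Psi,A\Psi}$. Let $c_p=a(\psi_p)$ if $P\psi_p=0$, and $c_p=a^*(\psi_p)$ otherwise. These operators annihilate the Slater determinant $\Psi_P$. Set
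\begin{equation*}
\cN=\sum_pc_p^*c_p,\qquad \KK=\sum_pe_p\,c_p^*c_p,\qquad \no S=\dG(S)-\Tr(SP).
\end{equation*}
Since $\cN\leq\KK/\eps+\Tr\indic(e\leq\eps)$ for all $\eps>0$ and $n\to\infty$, Lemma~\ref{lem:count} gives
\begin{equation}\label{eq:few}
\cN\leq o(n)\,(\KK+1).
\end{equation}

We use the standard bounds (see e.g.~\cite[Lemma~3.1]{BPS})
\begin{equation}\label{eq:fockbound}
\|\no S\Psi\|\leq C\|S\|_2\,\ip{\cN+1}_\Psi^{1/2},\qquad \|\dG(S)\Psi\|^2\leq\|\dG(S^*)\Psi\|^2+\|S\|_2^2\|\Psi\|^2 .
\end{equation}
If $S$ commutes with $P$, then $\no S$ commutes with $\cN$ and is bounded by $\|S\|\,\cN$. Let $Q$ and $Q'$ project on disjoint sets of basis vectors, and let $\cN_Q$ be the part of $\cN$ in the range of $Q$. Suppose that $S=QSQ'$ with $Q\leq P^\perp$, or that $S=Q'SQ$ with $Q\leq P$. Moving the $c_p$ of the range of $Q$ to the right and using the Cauchy--Schwarz inequality gives
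\begin{equation}\label{eq:lower}
\|\dG(S^*)\Psi\|^2\leq\|S\|_2^2\,\ip{\cN_Q}_\Psi .
\end{equation}

On the $N$-particle space we have $\mathsf H_N-E_N^{\rm HF}=\hbar\,(\KK+\WW_w)$, where
\begin{equation}\label{eq:W}
n\WW_v=\sum_{j<k}v(x_j-x_k)-\dG(v*\rho-v\odot P)+\tfrac12\Tr\big((v*\rho-v\odot P)P\big).
\end{equation}
In the rest of this section $v$ is any regular function, while $P$ and $\KK$ remain those associated with $w$. Inserting~\eqref{eq:bochner} in~\eqref{eq:W} gives
\begin{equation}\label{eq:wick}
\WW_v=\frac12\int\Big(X_\alpha^2-\|B_\alpha\|_2^2-\frac1n\no{f_\alpha(1-2P)f_\alpha}\Big)\dd\alpha .
\end{equation}
The diagonal blocks of $f_\alpha(1-2P)f_\alpha$ have norm at most $1$. Its off-diagonal blocks have Hilbert--Schmidt norm at most $2\sqrt n\|B_\alpha\|_2$. Thus~\eqref{eq:few}, \eqref{eq:lower} and Proposition~\ref{prop:pairs} give
\begin{equation}\label{eq:Q}
\ip{\KK+\WW_v}_\Psi=\cQ(\Psi)-\tfrac12\|J\|_2^2\|\Psi\|^2+o(1)\ip{\KK+1}_\Psi .
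\end{equation}
Here
\[
\cQ(\Psi)=\ip\KK_\Psi+\frac12\int\|X_\alpha\Psi\|^2\dd\alpha,
\]
and $J:L^2(\mathrm d\alpha)\to L^2(\Sigma)$ is the Hilbert--Schmidt operator $J\kappa=\int\kappa_\alpha\beta_\alpha\dd\alpha$. Both spaces are taken real. We also write $f_\kappa=\int\kappa_\alpha f_\alpha\dd\alpha$ and $X(\kappa)=X_{f_\kappa}$.

\subsection{Pair operators}
A \emph{test vector} is a finite sum $u=\sum_j\phi_j(\Lambda)\beta_{f_j}$, with real $\phi_j\in C_c^\infty(0,\infty)$ and real $f_j\in C_b^\infty$. It always comes with a fixed such representation, and we set
\begin{gather*}
B(u)=\sum_j\phi_j(\bL)B_{f_j},\qquad b^*(u)=\dG(B(u)),\qquad b(u)=b^*(u)^*,\\
q(u)=b^*(u)+b(u),\qquad y(u)=b^*(u)-b(u).
\end{gather*}
Then $[\KK,b^*(u)]=b^*(\Lambda u)$, and the operators $b^*(u)$ commute with each other. Since $e^{it\bL}$ preserves the operator norm, Fourier inversion gives $\|B(u)\|\leq C_un^{-1/2}$. The pair energies in $B(u)$ are bounded away from zero. In each pair, one of the two modes carries half of this energy, so~\eqref{eq:lower} and~\eqref{eq:fockbound} give
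\begin{equation}\label{eq:bK}
\|b(u)\Psi\|^2+\|b^*(u)\Psi\|^2\leq C_u\ip{\KK+1}_\Psi .
\end{equation}

Write $A\simeq A'$ if $R=A-A'$ and its adjoint satisfy $\|R\Phi\|\leq o(1)\|\Phi\|+Cn^{-1/2}\|\cN^{1/2}\Phi\|$ for all $\Phi$. We have the identity
\[
[\dG(S),\dG(S')]=\Tr(P[S,S'])+\no{[S,S']},
\]
and $\|[S,S']\|_2\leq2\|S\|\|S'\|_2$. Together with~\eqref{eq:fockbound} and Proposition~\ref{prop:pairs}, this gives
\begin{equation}\label{eq:ccr}
[b(u),b^*(u')]\simeq\ip{u,u'},\qquad [b(u),X_\alpha]\simeq\ip{u,\beta_\alpha}.
\end{equation}
In the second relation $C$ is uniform in $\alpha$, and the $o(1)$ tends to zero in $L^2(\mathrm d\alpha)$ by dominated convergence. The first relation also holds when $u$ or $u'$ is $\beta_\alpha$, with $B(\beta_\alpha)=B_\alpha$.

\subsection{A finite number of oscillators}\label{sec:osc}
Fix $\delta\in(0,1)$. Divide $(0,\infty)$ into open intervals whose endpoints have ratio at most $1+\delta$ and are not eigenvalues of $\Lambda$. Choose finitely many orthonormal test vectors $u_i$ such that the functions $\phi_j$ defining $u_i$ are supported in a single interval, whose left endpoint we call $\lambda_i$. Let $\Pi$ be the projection on their span. As the range of $J$ is orthogonal to $\ker\Lambda$, we can arrange that $\|(1-\Pi)J\|_2^2\leq\delta$. We then say that $\Pi$ is \emph{adapted} to $v$. On the range of $\Pi$, define
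\begin{gather*}
\Lambda_0u_i=\lambda_iu_i,\qquad \Gamma_v=\Pi JJ^*\Pi=\tfrac12\Pi\Lambda^{1/2}\sW_v\Lambda^{1/2}\Pi,\\
\Omega_0=\big(\Lambda_0^{1/2}(\Lambda_0+2\Gamma_v)\Lambda_0^{1/2}\big)^{1/2},\qquad T=\Omega_0^{-1/2}\Lambda_0^{1/2}\Pi J .
\end{gather*}
Write $b_i=b(u_i)$ and extend $b,q,y$ linearly to the range of $\Pi$. The Bogoliubov operators
\begin{equation*}
\tilde b(g)=\tfrac12q(\Lambda_0^{-1/2}\Omega_0^{1/2}g)-\tfrac12y(\Lambda_0^{1/2}\Omega_0^{-1/2}g)
\end{equation*}
satisfy $[\tilde b(g),\tilde b^*(g')]\simeq\ip{g,g'}$ and $q(\Pi J\kappa)=\tilde b(T\kappa)+\tilde b^*(T\kappa)$. Expanding and using~\eqref{eq:ccr}, we get
\begin{multline}\label{eq:diag}
\sum_i\lambda_ib_i^*b_i+\frac12\int q(\Pi\beta_\alpha)^2\dd\alpha-\frac12\Tr\Gamma_v\\
\simeq E_0(\Gamma_v)+\sum_i\tilde b^*(\Omega_0^{1/2}u_i)\,\tilde b(\Omega_0^{1/2}u_i),
\end{multline}
where $E_0(\Gamma_v)=\frac12\Tr(\Omega_0-\Lambda_0-\Gamma_v)$. For exact bosons this is an equality, and $E_0(\Gamma_v)$ is the ground state energy.

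Let $k_\omega(\lambda)=2\lambda/(\lambda^2+\omega^2)$, so that $\int_0^\infty k_\omega(\lambda)\dd\omega=\pi$ for $\lambda>0$. Put $M_\omega=J^*k_\omega(\Lambda)J$ and $M_\omega^0=J^*\Pi k_\omega(\Lambda_0)\Pi J$. We use the formula $\int_0^\infty\ln\frac{s^2+\omega^2}{t^2+\omega^2}\dd\omega=\pi(s-t)$ and the resolvent identity $T^*k_\omega(\Omega_0)T=M_\omega^0(1+M_\omega^0)^{-1}$. They give
\begin{equation}\label{eq:finite}
E_0(\Gamma_v)=\frac1{2\pi}\int_0^\infty\Tr G(M_\omega^0)\dd\omega,\qquad T^*T=\frac1\pi\int_0^\infty\frac{M_\omega^0}{1+M_\omega^0}\dd\omega .
\end{equation}
If $I\kappa=f_\kappa$, then $\sW_v=II^*$ and $M_\omega=I^*S_\omega^2I$. So the same formulas with $M_\omega$ in place of $M^0_\omega$ give $\cE(v)$ and the quadratic form $\kappa\mapsto\cV_v(f_\kappa)$.

On each of our intervals, $k_\omega$ varies by a factor at most $1+\delta$. For adapted $\Pi$ it follows that
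\[
\int_0^\infty\|M_\omega^0-M_\omega\|_1\dd\omega\leq\pi\delta\,(1+\|J\|_2^2),\qquad \|M_0^0\|\leq2\|\sW_v\|.
\]
Therefore, with $c_*=(1+2\|\sW_v\|)^{-1}$,
\begin{equation}\label{eq:approx}
\begin{gathered}
|E_0(\Gamma_v)-\cE(v)|\leq C_v\delta,\qquad \big|\|T\kappa\|^2-\cV_v(f_\kappa)\big|\leq C_v\delta\|\kappa\|^2,\\
2\,T^*\Omega_0^{-1}T\leq1-c_* .
\end{gathered}
\end{equation}
The last inequality is the resolvent identity at $\omega=0$. It expresses that a static charge is only partly screened.

\subsection{The lower bound and its stability}
The main step is the following proposition.

\begin{prop}\label{prop:boson}
Let $v$ be regular. Let $\Psi$ be a sequence of normalized $N$-particle states with $\limsup\ip{\KK+\WW_v}_\Psi\leq\cE(v)+\eta$ for some $\eta\in\R$. Then $\eta\geq0$ and $\ip\cN_\Psi=o(n)$. For $f=f_\kappa$ and $t\in\R$,
\begin{align*}
\limsup\big|\|X_f\Psi\|-\cV_v(f)^{1/2}\big|&\leq C\|\kappa\|\sqrt\eta,\\
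\limsup\big|\ip{e^{itX_f}}_\Psi-e^{-t^2\cV_v(f)/2}\big|&\leq C|t|\,\|\kappa\|\sqrt\eta,
\end{align*}
where $C$ depends only on an upper bound for $\|\sW_v\|$.
\end{prop}

\begin{proof}
\step{Step 1: localization} By~\eqref{eq:Q}, $\cQ(\Psi)$ is bounded. Hence $\ip\cN_\Psi=o(n)$ by~\eqref{eq:few}. Choose $m=o(n)$ with $\ip{\cN+1}_\Psi=o(m)$. Let $0\leq\theta\leq1$ be Lipschitz, with $\theta(0)=1$ and $\theta=0$ on $[1,\infty)$, and put $\Psi'=\theta(\cN/m)\Psi$. Then $\|\Psi-\Psi'\|\to0$.

Only the terms $\dG(B_\alpha)$ and $\dG(B_\alpha^*)$ of $X_\alpha$ change $\cN$, and they change it by $\pm2$. Thus
\[
\|[X_\alpha,\theta(\cN/m)]\Psi\|\leq Cm^{-1}\|B_\alpha\|_2\ip{\cN+1}_\Psi^{1/2},
\]
which tends to zero in $L^2(\mathrm d\alpha)$. Since $\theta^2+(1-\theta)^2\leq1$,
\begin{equation}\label{eq:ims}
\cQ(\Psi)\geq\cQ(\Psi')+\cQ(\Psi-\Psi')-o(1).
\end{equation}

\step{Step 2: the kinetic energy} Fix $\delta$ and an adapted $\Pi$. We claim that
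\begin{equation}\label{eq:kin}
\ip\KK_{\Psi'}\geq\sum_i\lambda_i\|b_i\Psi'\|^2-o(1).
\end{equation}
Let $A_i=B(\Lambda^{-1}u_i)$ and $Y_{p,i}=[c_p,\dG(A_i)]$. This is a linear combination of the $c^*_{p'}$, whose coefficients are, up to sign, a row or a column of $A_i$. Consequently
\begin{gather*}
\sum_pe_p\,c_p^*Y_{p,i}=b_i^*,\qquad \sum_pe_p\{Y_{p,i}^*,Y_{p,j}\}=\Tr(A_i^*\,\bL A_j)\to\ip{u_i,\Lambda^{-1}u_j},\\
\sum_pe_p\|Y_{p,i}^*\Phi\|^2\leq C\|A_i\|^2\ip\cN_\Phi\leq Cn^{-1}\ip\cN_\Phi .
\end{gather*}
The last line uses that the energies occurring in $A_i$ are bounded. The vectors $b_i\Psi'$ are bounded by~\eqref{eq:bK}, and $\cN\leq m=o(n)$ on them. Hence
\begin{align*}
0&\leq\sum_pe_p\Big\|\Big(c_p-\sum_i\lambda_iY_{p,i}b_i\Big)\Psi'\Big\|^2\\
&=\ip\KK_{\Psi'}-2\sum_i\lambda_i\|b_i\Psi'\|^2+\sum_{i,j}\lambda_i\lambda_j\ip{u_i,\Lambda^{-1}u_j}\ip{b_i\Psi',b_j\Psi'}+o(1).
\end{align*}
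As $\Pi\Lambda^{-1}\Pi\leq\Lambda_0^{-1}$, this proves~\eqref{eq:kin}.

\step{Step 3: the static charge} Let $g_\alpha=\Omega_0^{-1/2}\Lambda_0^{1/2}\Pi\beta_\alpha$, and define $Z_\alpha$ by
\begin{equation*}
X_\alpha=q(\Pi\beta_\alpha)+Z_\alpha=\tilde b(g_\alpha)+\tilde b^*(g_\alpha)+Z_\alpha .
\end{equation*}
By~\eqref{eq:ccr}, $[b_i,Z_\alpha]\simeq0$, with the same uniformity in $\alpha$. The cross term in $\frac12\int\|X_\alpha\Psi'\|^2\dd\alpha$ is therefore $2\re\int\ip{\tilde b(g_\alpha)\Psi',Z_\alpha\Psi'}\dd\alpha+o(1)$. Put
\begin{equation*}
\mathsf b^2=\sum_i\|\tilde b(\Omega_0^{1/2}u_i)\Psi'\|^2,\qquad \mathsf z^2=\int\|Z_\alpha\Psi'\|^2\dd\alpha .
\end{equation*}
By~\eqref{eq:approx},
\[
\int\|\tilde b(g_\alpha)\Psi'\|^2\dd\alpha\leq\|T^*\Omega_0^{-1}T\|\,\mathsf b^2\leq\tfrac12(1-c_*)\,\mathsf b^2.
\]
So the cross term is at least $-\sqrt{1-c_*}\,(\mathsf b^2+\mathsf z^2/2)-o(1)$. Combining this with \eqref{eq:Q}, \eqref{eq:diag}, \eqref{eq:approx}, \eqref{eq:ims} and~\eqref{eq:kin} gives
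\begin{equation}\label{eq:excess}
\limsup\Big(\cQ(\Psi-\Psi')+\frac{c_*}4(\mathsf b^2+\mathsf z^2)\Big)\leq\eta+C_v\delta .
\end{equation}
Since $\delta$ is arbitrary, $\eta\geq0$.

\step{Step 4: the Gaussian law} Let $X=X_f$ and $\tilde b=\tilde b(T\kappa)$. By Step~3,
\begin{equation*}
\|\tilde b\Psi'\|+\|X\Psi'-\tilde b^*\Psi'\|\leq2\|\kappa\|(\mathsf b+\mathsf z),\qquad [\tilde b,X]\simeq[\tilde b,\tilde b^*]\simeq\|T\kappa\|^2 .
\end{equation*}
Also $\|X(\Psi-\Psi')\|^2\leq2\|\kappa\|^2\cQ(\Psi-\Psi')$. The first estimate follows from~\eqref{eq:approx} and~\eqref{eq:excess} as $\delta\to0$.

For the second, note that $e^{isX}$ implements, up to a phase, the unitary $\mathcal U=e^{isf/\sqrt n}$. We have $\mathcal U^*P^\perp\mathcal U\leq2P^\perp+2P\mathcal U^*P^\perp\mathcal UP$ and $\|[P,\mathcal U]\|_2^2\leq2s^2\|B_f\|_2^2$. Since $\cN=2\,\dG(P^\perp)$ on $N$-particle states, the expectation of $\cN$ in $e^{isX}\Psi'$ is $o(n)$, locally uniformly in $s$. Using
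\[
[\tilde b,e^{itX}]=i\int_0^te^{i(t-s)X}[\tilde b,X]e^{isX}\dd s,
\]
we find that $\varphi(t)=\ip{e^{itX}}_{\Psi'}$ satisfies
\begin{equation*}
\varphi'(t)=i\ip{X\Psi',e^{itX}\Psi'}=-t\|T\kappa\|^2\varphi(t)+O\big(\|\kappa\|(\mathsf b+\mathsf z)\big)+o(1),
\end{equation*}
with a universal constant in the $O$ term. We integrate this equation and let $\delta\to0$.
\end{proof}

\subsection{Trial states}
Keep $\delta$ and $\Pi$ as in Section~\ref{sec:osc}, without requiring $\Pi$ to be adapted. Let $\mathfrak b_i$ be exact bosonic annihilation operators, and $\mathfrak q_i=\mathfrak b_i+\mathfrak b_i^*$. For a matrix $\Gamma\geq0$ on the range of $\Pi$, the operator
\begin{equation*}
\mathfrak h(\Gamma)=(1+\delta)\sum_i\lambda_i\mathfrak b_i^*\mathfrak b_i+\frac12\sum_{i,j}\Gamma_{ij}\mathfrak q_i\mathfrak q_j-\frac12\Tr\Gamma
\end{equation*}
has ground state energy $(1+\delta)E_0(\Gamma/(1+\delta))$.

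\begin{lem}\label{lem:trial}
Let $\phi$ be a unit vector obtained by applying a polynomial in the $\mathfrak b_i^*$ to the bosonic vacuum. Let $\Phi$ be the same polynomial in the $b_i^*$ applied to $\Psi_P$. Then $\|\Phi\|\to1$, and $\Phi$ lies in the spectral subspace $\{\cN\leq m,\ \KK\leq m\}$ for some $m$ independent of $\hbar$. For every regular $v$,
\begin{equation*}
\limsup\ip{\KK+\WW_v}_\Phi\leq\ip{\phi,\mathfrak h(\Gamma_v)\phi}.
\end{equation*}
\end{lem}

\begin{proof}
Each $b_i^*$ raises $\cN$ by $2$ and $\KK$ by a bounded amount. On states with bounded $\cN$, the errors in~\eqref{eq:ccr} tend to zero and $X_\alpha=\dG(B_\alpha+B_\alpha^*)+O(n^{-1/2})$. We move $\KK$ and all annihilation operators to the right, where they vanish on $\Psi_P$. In the limit this reproduces the bosonic Wick rule. So $\|\Phi\|\to1$, and
\begin{align*}
\ip\KK_\Phi&\to\sum_{i,j}\ip{u_i,\Lambda u_j}\ip{\mathfrak b_i\phi,\mathfrak b_j\phi},\\
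\|X_\alpha\Phi\|^2&\to\Big\|\sum_i\ip{u_i,\beta_\alpha}\mathfrak q_i\phi\Big\|^2+\|(1-\Pi)\beta_\alpha\|^2 .
\end{align*}
The last convergence is dominated by $C(1+|k|)$. We conclude with~\eqref{eq:Q} and $\Pi\Lambda\Pi\leq(1+\delta)\Lambda_0$.
\end{proof}

\section{The case of singular interactions}\label{sec:singular}

In this section (S) holds, so that $n=(2\pi)^{-3}\hbar^{-2}$. We show that the short range Gaussians in~\eqref{eq:wr} are negligible. Write $\eps_\ell=\ell\ln(2/\ell)$, $P_0=\indic(e\leq1)$ and $P_\pm=\indic(\pm(F-\mu_\hbar)>\hbar)$. The one-particle input is a Morawetz estimate, as in~\cite{PV}.

\begin{lem}\label{lem:mor}
For $1\leq E\leq2/\hbar$, the density of $\indic(e\leq E)$ is bounded by $CnE$. For $\hbar^2\leq\ell\leq1$,
\begin{equation}\label{eq:shell}
\iint v_\ell(x-y)|P_0(x,y)|^2\dd x\dd y\leq Cn\,\eps_\ell .
\end{equation}
\end{lem}

\begin{proof}
Let $u$ be a unit vector in the range of $\indic(e\leq E)$. Take $\chi\in C_c^\infty$ equal to $1$ near $\{U\leq\mu+2\}$, and put $u_1=\chi u$ and $u_2=u-u_1$. By~\eqref{eq:tight}, $(F_0-\mu_\hbar)u_j=\hbar g_j$ with $\|g_j\|\leq CE$. Since $U_\hbar-\mu_\hbar\geq1$ on the support of $u_2$, we get $\|u_2\|\leq C\hbar E$. Then~\eqref{eq:sup} gives $|u_2|^2\leq CE^2/\hbar\leq CnE$.

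Fix $z\in\R^3$ and any $\ell>0$, and let $\psi=(\ell^2+|x-z|^2)^{1/2}$. Then
\[
|\nabla\psi|\leq1,\qquad 0\leq\Delta\psi\leq\frac3{|x-z|},\qquad \nabla^2\psi\geq\ell^2\psi^{-3},\qquad \Delta^2\psi=-15\ell^4\psi^{-7}.
\]
Pairing the equation for $u_1$ with $\mathcal Mu_1=2\nabla\psi\cdot\nabla u_1+u_1\Delta\psi$ gives
\begin{equation*}
\hbar^2\int\Big(\nabla\bar u_1\cdot\nabla^2\psi\,\nabla u_1-\tfrac14|u_1|^2\Delta^2\psi\Big)=\int|u_1|^2\nabla\psi\cdot\nabla U_\hbar+\hbar\re\ip{\mathcal Mu_1,g_1}.
\end{equation*}
By Hardy's inequality the right side is at most $CE$. Therefore
\begin{equation}\label{eq:mor}
\int_{B(z,2\ell)}\big(|\opp u_1|^2+\hbar^2\ell^{-2}|u_1|^2\big)\leq CE\ell .
\end{equation}
Letting $\ell\to0$ gives $|u_1(z)|^2\leq CnE$, which proves the first claim.

Now take $E=1$ and $\hbar^2\leq\ell\leq1$. Pair the equation with $\chi_\ell^2u_1$, where $\chi_\ell$ is a cutoff between $B(z,\ell)$ and $B(z,2\ell)$. By~\eqref{eq:mor} and the local Lipschitz bound on $U_\hbar$, we get $|U_\hbar(z)-\mu_\hbar|\int\chi_\ell^2|u_1|^2\leq C\ell$. Thus, for a fixed $R$,
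\begin{equation*}
\int_{B(z,\ell)}|u|^2\leq C\ell+C\,\indic_{|z|\leq R}\min\Big(1,\frac{\ell}{|U_\hbar(z)-\mu_\hbar|}\Big).
\end{equation*}
We apply this to $P_0(\cdot,z)$, whose squared norm is $P_0(z,z)\leq Cn$, and integrate in $z$. We have $\Tr P_0\leq Cn$, and $|\{|U_\hbar-\mu_\hbar|\leq s\}|\leq Cs$ for $s\leq1$ by (P). Hence $\iint_{|x-y|\leq\ell}|P_0|^2\leq Cn\eps_\ell$. Summing over the radii $2^j\ell$ gives~\eqref{eq:shell}. For radii larger than $1$ we just use $\Tr P_0\leq Cn$.
\end{proof}

\begin{prop}\label{prop:short}
For $0<\ell\leq1$, we have $\WW_{v_\ell}\geq-C\eps_\ell(\KK+1)$. If $\Phi$ lies in $\{\cN\leq m,\ \KK\leq m\}$ and $m\hbar\leq1$, then $\ip{\WW_{v_\ell}}_\Phi\leq C_m\eps_\ell\|\Phi\|^2$.
\end{prop}

\begin{proof}
Write $v=v_\ell$.

\step{Step 1: very short range} Let $\ell\leq\hbar^2$. We have $0\leq v\odot P\leq v*\rho\leq CN\ell^3$, so~\eqref{eq:W} gives $\WW_v\geq-CN^2\ell^3/n\geq-C\ell$. In the state $\Phi$, all particles lie in the range of $\indic(F\leq\mu_\hbar+1)$, whose density is at most $CN$. The pair density of $\Phi$ is thus at most $CN$ times its density, and the same computation gives the upper bound. From now on $\ell\geq\hbar^2$, so that $1/n\leq C\ell$.

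\step{Step 2: an identity} For $f=f_\alpha/\sqrt n$, write $f=A+A^*+D$ with
\begin{equation*}
A=P_+fP_-+P_+fP_0+P_0fP_-,\qquad D=P_+fP_++P_0fP_0+P_-fP_- .
\end{equation*}
Put $\sA=\dG(A^*)$ and $\sD=\no D$, so that $X_\alpha=\sA+\sA^*+\sD$. Reordering the terms of $X_\alpha^2$ in~\eqref{eq:wick} gives
\begin{multline}\label{eq:identity}
2\WW_v=\int\Big((2\sA+\sD)^*(2\sA+\sD)+\sA^2+\sA^{*2}-2\sA^*\sA\\
+\no R-\|P_0B_\alpha P_0\|_2^2\Big)\dd\alpha ,
\end{multline}
where $R=[A^*,A]+[D,A]+[A^*,D]-f(1-2P)f$. With $\tau=(1-2P)P_0$, the blocks of this self-adjoint operator are
\begin{align*}
R_{++}&=-P_+f(P_++P_0+\tau)fP_+,& R_{+0}&=-P_+f(P_0+\tau)fP_0,\\
R_{--}&=P_-f(P_-+P_0-\tau)fP_-,& R_{0-}&=P_0f(P_0-\tau)fP_-,\\
R_{00}&=-P_0f\tau fP_0,& R_{+-}&=-P_+f\tau fP_- .
\end{align*}

The blocks $R_{++}$ and $R_{--}$ have norm at most $2/n$ and act where $e>1$. They contribute at most $C\ell\,\KK$ in absolute value. The block $R_{00}$ and the last term of~\eqref{eq:identity} each contribute at most $\int\|P_0fP_0\|_2^2\dd\alpha$, which is $O(\eps_\ell)$ by~\eqref{eq:shell}.

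After integration in $\alpha$, the off-diagonal blocks are blocks of operators $n^{-1}v\odot Q$, with $Q=P_0QP_0$ and $\|Q\|\leq2$. Their squared Hilbert--Schmidt norms are at most
\[
\frac4{n^2}\iint v(x-y)^2P_0(x,x)P_0(y,y)\dd x\dd y\leq C\ell^3.
\]
By~\eqref{eq:lower} they contribute at most $C\ell^{3/2}(\KK+1)$.

\step{Step 3: the lowering operators} We claim that
\begin{equation}\label{eq:key}
\int\sA^*\sA\dd\alpha\leq C\ell^2\eps_\ell\,\KK .
\end{equation}
First, Proposition~\ref{prop:pairs} and $\Tr P_0\leq Cn$ give $\int\|A\|_2^2\dd\alpha\leq C/\ell$.

Let $j_*\geq1$ be the least integer with $2^{j_*}\geq\min(\hbar^{-1},\ell^{-4})$. Let $Q_j^\pm=P_\pm\indic(2^{j-1}<e\leq2^j)$ for $1\leq j<j_*$, and $Q_{j_*}^\pm=P_\pm\indic(e>2^{j_*-1})$. Then $A=\sum_{j\leq j_*}A_j$, where
\begin{equation*}
A_j=Q_j^+f\tilde Q_j^-+\tilde Q_j^+fQ_j^-,\qquad \tilde Q_j^-=P_0+\sum_{i\leq j}Q_i^-,\qquad \tilde Q_j^+=P_0+\sum_{i<j}Q_i^+ .
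\end{equation*}
Let $\KK_j$ be the part of $\KK$ in the ranges of $Q_j^\pm$.

Suppose that $j<j_*$ or that $2^{j_*}\geq1/\hbar$. Then the densities of $\tilde Q_j^\pm$ are at most $Cn2^j$, by Lemmas~\ref{lem:fock} and~\ref{lem:mor}. With $Q_x=Q(\cdot,x)$, we have $\dG(\tilde Q_j^-fQ_j^+)=\int f(x)\,a^*(\tilde Q_{j,x}^-)a(Q_{j,x}^+)\dd x$. By~\eqref{eq:bochner} and Young's inequality,
\begin{equation*}
\int\|\dG(\tilde Q_j^-fQ_j^+)\Psi\|^2\dd\alpha\leq\frac{\|v\|_{L^1}}n\int\tilde Q_j^-(x,x)\,\|a(Q_{j,x}^+)\Psi\|^2\dd x\leq C\ell^3\ip{\KK_j}_\Psi .
\end{equation*}
The other term of $\dG(A_j^*)$ is treated in the same way, after anticommuting its two factors. Thus $\int\|\dG(A_j^*)\Psi\|^2\dd\alpha\leq C\ell^3\ip{\KK_j}_\Psi$.

In the remaining case, $j=j_*$ and $2^{j_*}\geq\ell^{-4}$. The same bound then follows from~\eqref{eq:lower} and $\int\|A\|_2^2\dd\alpha\leq C/\ell$. Since $j_*\leq C\ln(2/\ell)$, the Cauchy--Schwarz inequality in $j$ gives~\eqref{eq:key}.

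\step{Step 4: conclusion} By~\eqref{eq:fockbound} and~\eqref{eq:key}, for a unit vector $\Psi$,
\begin{equation*}
\int\|\sA\Psi\|\,\|\sA^*\Psi\|\dd\alpha\leq C\big(\ell^2\eps_\ell\ip\KK_\Psi\big)^{1/2}\big(\ell^2\eps_\ell\ip\KK_\Psi+\ell^{-1}\big)^{1/2}\leq C\eps_\ell\ip{\KK+1}_\Psi .
\end{equation*}
So every term of~\eqref{eq:identity} except the first is bounded in absolute value by $C\eps_\ell(\KK+1)$. The first is nonnegative, which proves the lower bound.

For the upper bound it remains to estimate $\sD\Phi$. The part of $D$ commuting with $P$ has norm at most $n^{-1/2}$, and the rest is $P_0(B_\alpha+B_\alpha^*)P_0$. Hence $\int\|\sD\Phi\|^2\dd\alpha\leq C_m(n^{-1}+\eps_\ell)\|\Phi\|^2$ by~\eqref{eq:fockbound} and~\eqref{eq:shell}.
\end{proof}

\section{Proof of the random phase approximation}

In case (S), put $\eta_r=C\int_0^r\eps_\ell\,\ell^{-1-a}\dd\ell$. It tends to zero with $r$ because $a<1$. Integrating Proposition~\ref{prop:short} gives
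\begin{equation}\label{eq:reduce}
\WW_w\geq\WW_{w_r}-\eta_r(\KK+1),\qquad \ip{\WW_w-\WW_{w_r}}_\Phi\leq C_m\eta_r\|\Phi\|^2
\end{equation}
for the trial states $\Phi$ of Lemma~\ref{lem:trial}. In case (R) we set $w_r=w$ and $\eta_r=0$.

The function $G$ is decreasing, and $G(st)\geq s^2G(t)$ for $s\geq1$ and $t\geq0$. By the min-max principle and~\eqref{eq:finite}, $\cE(v)$ and $E_0(\Gamma)$ are nonincreasing in $\sW_v$ and $\Gamma$. They also satisfy $\cE(sv)\geq s^2\cE(v)$ and $E_0(s\Gamma)\geq s^2E_0(\Gamma)$ for $s\geq1$. By monotone convergence, $\cE(w_r)$ decreases to $\cE(w)\in[-\infty,0]$ as $r\to0$.

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Let $\mathsf e_N=(E_N-E_N^{\rm HF})/\hbar$. Fix $\delta$, $\Pi$ and $\phi$ as in Lemma~\ref{lem:trial}, apply~\eqref{eq:reduce}, and let $r\to0$. This gives $\limsup\mathsf e_N\leq\ip{\phi,\mathfrak h(\Gamma_w)\phi}$. Minimizing over $\phi$, we obtain for every $r$
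\begin{equation*}
\limsup\mathsf e_N\leq(1+\delta)\,E_0\Big(\frac{\Gamma_w}{1+\delta}\Big)\leq\frac{E_0(\Gamma_{w_r})}{1+\delta} .
\end{equation*}
Choose $\Pi$ adapted to $w_r$ and use~\eqref{eq:approx}. Letting $\delta\to0$ and then $r\to0$ gives $\limsup\mathsf e_N\leq\cE(w)$.

For the lower bound, take $r$ with $\eta_r<1/2$ and put $v=w_r/(1-\eta_r)$. By~\eqref{eq:reduce},
\begin{equation}\label{eq:final}
\KK+\WW_w\geq(1-\eta_r)(\KK+\WW_v)-\eta_r .
\end{equation}
Proposition~\ref{prop:boson}, applied along subsequences, yields
\begin{equation*}
\liminf\mathsf e_N\geq(1-\eta_r)\,\cE(v)-\eta_r\geq\frac{\cE(w_r)}{1-\eta_r}-\eta_r .
\end{equation*}
The right side is finite, so $\cE(w)$ is finite by the upper bound. Letting $r\to0$ ends the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:fluct} and~\ref{thm:com}]
\step{Step 1: static statements} Keep $v=w_r/(1-\eta_r)$. By Theorem~\ref{thm:energy} and~\eqref{eq:final}, the states $\Psi_N$ satisfy the hypothesis of Proposition~\ref{prop:boson} with a number $\eta$ that tends to zero with $r$. By Fourier inversion, the function $f$ of Theorem~\ref{thm:fluct} can be written $f_\kappa$ with $\|\kappa\|$ bounded independently of $r$. In case (S) this uses the lower bound on $\widehat w_1$. Moreover $\sW_v\to\sW_w$ in norm, so $\cV_v(f)\to\cV_w(f)$. Letting $r\to0$ proves the convergence of the second moment and of the characteristic function.

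We also have $\|\gamma_N-P\|_2^2\leq2\Tr(\gamma_NP^\perp)=\ip\cN_{\Psi_N}=o(n)$. Since $\hbar^{-1}\|[f,P]\|_{\mathcal L^2}^2=2\|B_f\|_2^2$, Theorem~\ref{thm:com} follows from~\eqref{eq:pairs} with $\phi=1$.

\step{Step 2: equations of motion} Assume now (R), take $v=w$, and let $\Psi$ be a ground state. Put $\HH=(\mathsf H_N-E_N)/\hbar$, so that $\HH\Psi=0$. Let $\Phi$ be any sequence with $\ip{\HH+1}_\Phi$ bounded. By~\eqref{eq:Q} and~\eqref{eq:few}, $\cQ(\Phi)$ is bounded and $\ip\cN_\Phi=o(n)$. For a test vector $u$, we claim that
\begin{equation}\label{eq:eom}
\begin{aligned}
\ip{\HH\Phi,q(u)\Psi}&=\ip{\Phi,y(\Lambda u)\Psi}+o(1),\\
\ip{\HH\Phi,y(u)\Psi}&=\ip{\Phi,(q(\Lambda u)+2X(J^*u))\Psi}+o(1).
\end{aligned}
\end{equation}
Indeed, the left sides are matrix elements of commutators with $\KK+\WW_w$. The commutators with $\KK$ are exactly $y(\Lambda u)$ and $q(\Lambda u)$. In $[X_\alpha^2,b]=X_\alpha[X_\alpha,b]+[X_\alpha,b]X_\alpha$ and in its adjoint, we use~\eqref{eq:ccr}. We let $X_\alpha$ act on one of the vectors $\Phi,\Psi$ and the error act on the other. Finally, the last term of~\eqref{eq:wick} has a commutator $\simeq0$ with $b(u)$, by the identity preceding~\eqref{eq:ccr} and the bounds on its blocks.

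\step{Step 3: the spectral measure} Write $f=f_\kappa$, and fix $\omega>0$, $\delta$ and an adapted $\Pi$. Put
\begin{gather*}
\kappa'=(1+M_\omega)^{-1}\kappa,\qquad u=(\Lambda^2+\omega^2)^{-1}\Pi J\kappa',\\
\Phi_0=(\HH^2+\omega^2)^{-1}X_f\Psi,\qquad \Phi_1=\HH\Phi_0 .
\end{gather*}
Both $\Phi_0$ and $\Phi_1$ are admissible in~\eqref{eq:eom}, and $X_f\Psi=\HH\Phi_1+\omega^2\Phi_0$. Hence
\begin{equation*}
\ip{X_f\Psi,y(\Lambda u)\Psi}=\big\langle\Phi_1,\big(q(\Pi J\kappa')+X(J^*k_\omega(\Lambda)\Pi J\kappa')\big)\Psi\big\rangle+o(1).
\end{equation*}

Inequality~\eqref{eq:excess} holds with $\eta=0$ for every $\delta$, and $\Psi'$ does not depend on $\delta$. So $\cQ(\Psi-\Psi')\to0$. Together with~\eqref{eq:bK} and the bound on $\mathsf z$, this gives
\[
\limsup\|(q(\Pi J\kappa')-X(\kappa'))\Psi\|\leq C\sqrt\delta.
\]
As $\kappa'+M_\omega\kappa'=\kappa$, the right side above is $\ip{\Phi_1,X_f\Psi}+O(\sqrt\delta)+o(1)$. The real part of the left side is $\frac12\ip{[X_f,y(\Lambda u)]}_\Psi$. By~\eqref{eq:ccr} it tends to $\ip{J\kappa,\Lambda u}=\frac12\ip{\kappa,M_\omega\kappa'}+O(\sqrt\delta)$. Letting $\delta\to0$,
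\begin{equation*}
\ip{X_f\Psi,k_\omega(\HH)X_f\Psi}\to\ip{\kappa,M_\omega(1+M_\omega)^{-1}\kappa}=\ip{\Lambda f,(\Omega^2+\omega^2)^{-1}\Lambda f}.
\end{equation*}

Let $\nu_\hbar$ be the spectral measure of $\HH$ in $X_f\Psi$, and $\nu$ that of $\Omega$ in $(2\Omega)^{-1/2}\Lambda f$. We have shown that $\int k_\omega\dd\nu_\hbar\to\int k_\omega\dd\nu$ for all $\omega>0$. By uniqueness for the Stieltjes transform in the variable $\lambda^2$, $\nu_\hbar$ converges vaguely to $\nu$ on $(0,\infty)$. By Step~1, the total masses converge to $\cV_w(f)=\nu((0,\infty))$. The convergence therefore holds against all bounded continuous functions, which proves~\eqref{eq:dyn}.
\end{proof}

\end{document}
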